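# A central limit theorem for pseudolikelihood estimation in spin glasses at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2007 Chatterjee proved that the maximum pseudolikelihood estimator of the inverse temperature of an Ising model is $\sqrt N$-consistent whenever the coupling matrix has bounded operator norm and the free energy is positive. He asked for its limit law, and whether that law can be non-Gaussian at a phase transition. We answer both questions under exactly his hypotheses. The studentized estimator is asymptotically standard normal, with the optimal Berry–Esseen rate. Without studentization, every limit is a Gaussian scale mixture, and non-Gaussian mixtures occur. For the Sherrington–Kirkpatrick model the limit is Gaussian at every temperature, and we compute its variance.

## 1. Introduction and results

Let $J$ be a known symmetric $N\times N$ matrix with zero diagonal. We observe one sample $\sigma\in\{\pm1\}^N$ from
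$$P_\beta(\sigma)=2^{-N}\exp\big(\tfrac\beta2\,\sigma\cdot J\sigma-N\psi(\beta)\big),\qquad\beta>0.$$
The maximum pseudolikelihood estimator $\hat\beta$ is the root of
$$U(b)=\sum_i(J\sigma)_i\big(\sigma_i-\tanh(b(J\sigma)_i)\big).$$
Chatterjee [5] proved that $\hat\beta-\beta=O_P(N^{-1/2})$ if
$$\sup_N\|J\|<\infty,\qquad\liminf_N\psi(\beta)>0.\tag{H}$$
He verified (H) for the Sherrington–Kirkpatrick (SK) and Hopfield models. In [5, §1.6] he left open the central limit theorem, "with the tantalizing possibility that non-Gaussian limits hold at the critical temperatures."

**Previous results.** Comets and Janžura [9] proved a studentized central limit theorem for finite-range lattice fields. The most general result I know is due to Deb [10], and also covers dense graphs. It requires bounded row sums $\sum_j|J_{ij}|$. In its general form it assumes that the studentizing variance stays away from zero, and it gives no rate.

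In the SK model the row sums have order $\sqrt N$, and only consistency was known [5, 8]. The recent limit theory in [12] concerns subcritical ferromagnets on random graphs, where (H) fails.

**New results.** Let $\sigma^i$ be $\sigma$ with spin $i$ flipped, and put $D_if=\frac12\sigma_i(f(\sigma)-f(\sigma^i))$. Define
$$I(b)=-U'(b),\qquad Q(b)=\sum_i(J\sigma)_i\operatorname{sech}^2(b(J\sigma)_i)\,D_iU(b),\qquad \hat V=\frac{NQ(\hat\beta)}{I(\hat\beta)^2}.$$
Given $\hat\beta$, the statistic $\hat V$ takes $O(N^2)$ operations to compute. Let $Z$ be standard normal, with distribution function $\Phi$.

**Theorem 1.** For all $M,\psi_0>0$ there is $C<\infty$ with the following property. If $\beta\|J\|\le M$ and $\psi(\beta)\ge\psi_0$, then with probability at least $1-C/N$ the root $\hat\beta$ exists, is unique and positive, and $C^{-1}\le\hat V/\beta^2\le C$. Moreover,
$$\sup_z\Big|P_\beta\Big(\sqrt{N/\hat V}\,(\hat\beta-\beta)\le z\Big)-\Phi(z)\Big|\le\frac C{\sqrt N},$$
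however the statistic is defined on the exceptional event.

This gives confidence intervals at every temperature. The rate is optimal: if $J$ is the adjacency matrix of a perfect matching, the statistic is a function of a binomial variable and has atoms of order $N^{-1/2}$. The constant $C$ comes from a compactness argument and is not explicit.

**Theorem 2.** Under (H), every subsequential limit of $\sqrt N(\hat\beta-\beta)$ has the form $\sqrt VZ$, where $V$ is independent of $Z$ and bounded away from $0$ and $\infty$. There are models satisfying (H), at a point of phase coexistence, whose limit is not Gaussian.

In the SK model, $J_{ij}=g_{ij}/\sqrt N$ for $i<j$, with independent standard Gaussian $g_{ij}$. For a probability measure $\nu$ on $[0,1]$, let $\Psi$ and $X$ solve
$$\Psi_q+\tfrac{\beta^2}2\big(\Psi_{xx}+\nu[0,q]\Psi_x^2\big)=0,\qquad\Psi(1,x)=\log\cosh x,$$
$$dX_q=\beta^2\nu[0,q]\,\Psi_x(q,X_q)\,dq+\beta\,d\mathsf B_q,\qquad X_0=0,$$
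where $\mathsf B$ is a Brownian motion. The Parisi measure $\mu$ is the unique minimizer [2] of
$$\mathcal P(\nu)=\Psi(0,0)-\tfrac{\beta^2}2\int_0^1q\,\nu[0,q]\,dq.$$
Take $\nu=\mu$, and put $Y=X_1$, $m_q=E[\tanh Y\mid X_q]$ and
$$a=E[Y^2\operatorname{sech}^2Y],\quad\kappa=E[(1-Y\tanh Y)\operatorname{sech}^2Y],\quad\rho(q)=E[m_qY\operatorname{sech}^2Y].$$

**Theorem 3.** In the SK model, for every $\beta>0$ and almost every realization of $(g_{ij})$,
$$\sqrt N(\hat\beta-\beta)\Rightarrow\mathcal N(0,V(\beta)),\qquad V(\beta)=\frac{\beta^2}a+\frac{\beta^4}{a^2}\Big(\kappa^2+\int\rho^2\,d\mu\Big).$$
For $\beta\le1$, which includes the critical point,
$$V(\beta)=1+\frac{e^{\beta^2/2}}{E[Z^2\operatorname{sech}(\beta Z)]}.$$

**Method.** We start from the idea of Mukherjee and Tagami [13] for random permutations. Each term of the pseudolikelihood score is conditionally centered, so it is orthogonal to everything that does not involve its own coordinates. This can give a central limit theorem without any control of the normalizing constant. Conditional centering is also the basis of [9, 10].

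The proof in [13] also uses approximate independence of the coordinates, which fails here. We instead turn the centering into an integration by parts and normalize by a random variance. The main difficulty is to show that this variance never degenerates (Sections 3 and 4). Section 6 finds its limit in the SK model.

## 2. Conditional centering and derivative bounds

Put $K=\beta J$ and $y=K\sigma$. Replacing $(J,\beta)$ by $(K,1)$ divides $\hat\beta$ by $\beta$ and $\hat V$ by $\beta^2$, so we take $\beta=1$ until Section 6. Constants $c,C>0$ depend only on $M$, $\psi_0$ and, where relevant, the order of a derivative. We write $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_F$ for the Euclidean, operator and Frobenius norms.

Let $\chi(x)=x\tanh x$ and $v(x)=x\operatorname{sech}^2x$. Put $t_i=\tanh y_i$, $w_i=\operatorname{sech}^2y_i$ and $v_i=v(y_i)$. Our basic quantities are
$$S=U(1)=\sigma\cdot K\sigma-\sum_l\chi(y_l),\qquad A=I(1)=v\cdot y,\qquad T=Q(1)=v\cdot DS.$$

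The function $D_if$ does not depend on $\sigma_i$, and
$$D_i(fg)=fD_ig+g(\sigma^i)D_if=fD_ig+gD_if-2\sigma_iD_if\,D_ig.$$
Given the other spins, $\sigma_i$ has mean $t_i$ and variance $w_i$. Suppose each $u_i$ is a function not depending on $\sigma_i$, and set $\delta(u)=\sum_iu_i(\sigma_i-t_i)$. Conditioning on the other spins gives
$$E[\delta(u)f]=E\sum_iw_iu_iD_if.\tag{1}$$
Since $S=\delta(y)$, we have $ES^2=ET$.

Call $G:\{\pm1\}^N\to\mathbb R^N$ *regular* if $|G|\le C\sqrt N$ and the matrix $DG=(D_jG_i)_{i,j}$ has $\|DG\|\le C$, for every $\sigma$. Both $\sigma$ and $y$ are regular.

As in [5], we use the Schur test: a matrix whose entries are bounded in modulus by $B_{ij}^2$ has norm at most $\|B\|^2$. If $\phi'$ and $\phi''$ are bounded, then
$$D_j\phi(G_i)=\phi'(G_i)D_jG_i+O\big((D_jG_i)^2\big).$$
So applying $\phi$ to each coordinate preserves regularity. The product rule gives
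$$|D(G\cdot G')|\le C\sqrt N\quad\text{for regular }G,G'.\tag{2}$$

Let $D^kS$ be the tensor $(D_{i_1}\cdots D_{i_k}S)$. Its entries with a repeated index vanish.

**Lemma 4.** For $k\ge1$ and $x\in\mathbb R^N$, we have $\|\sum_jx_jD_jD^kS\|_F\le C|x|$ and $\|D^kS\|_F\le C\sqrt N$. In particular, $DS$ is regular.

*Proof.* Write $\chi''(x)=\int e^{\mathrm i\xi x}\omega(\xi)\,d\xi$, where $\omega$ is a Schwartz function. Put
$$B_{li}=K_{li}\int_0^1e^{-2\mathrm ir\xi\sigma_iK_{li}}\,dr.$$
Then $|B_{li}|\le|K_{li}|$ and $|B_{li}-K_{li}|\le|\xi|K_{li}^2$, so $\|B\|\le C(1+|\xi|)$. For $k\ge2$ distinct indices,
$$D_{i_1}\cdots D_{i_k}\chi(y_l)=\int(\mathrm i\xi)^{k-2}\omega(\xi)\,e^{\mathrm i\xi y_l}B_{li_1}\cdots B_{li_k}\,d\xi.\tag{3}$$
Thus $D^2S$ is the off-diagonal part of $2K-\int B^{\mathsf T}\operatorname{diag}(e^{\mathrm i\xi y_l})B\,\omega\,d\xi$. This proves the first bound for $k=1$.

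For $k\ge2$, by (3) we must bound the tensor with entries
$$\sum_le^{\mathrm i\xi y_l}\Big((Bx)_l-\sum_{p\le k}B_{li_p}x_{i_p}\Big)B_{li_1}\cdots B_{li_k}.$$
Let $B_l$ be row $l$ of $B$. For scalars or vectors $\alpha_l$ and $r\ge1$,
$$\Big\|\sum_l\alpha_l\otimes B_l^{\otimes r}\Big\|_F\le\|B\|^r\Big(\sum_l|\alpha_l|^2\Big)^{1/2}.$$
Apply this with $\alpha_l=e^{\mathrm i\xi y_l}(Bx)_l$ and $r=k$, and with $\alpha_l=e^{\mathrm i\xi y_l}(B_{lj}^2x_j)_j$ and $r=k-1$. Then integrate in $\xi$.

The second bound follows from (2) when $k=1$, since $S=y\cdot(\sigma-t)$. For $k\ge2$ it follows from the first bound applied to coordinate vectors. ∎

Consequently
$$|A|,|T|\le CN,\qquad|DA|,|DT|\le C\sqrt N,\qquad ES^2\le CN.\tag{4}$$

The formula for $P=P_1$ gives
$$P(\sigma\cdot y\le\psi_0N)\le e^{-\psi_0N/2}.\tag{5}$$
We also have, with $c$ depending on $\varepsilon$,
$$\sigma\cdot y\ge\varepsilon N\quad\Longrightarrow\quad\#\{i:\varepsilon/4\le|y_i|\le4M^2/\varepsilon\}\ge cN.\tag{6}$$
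Indeed, since $|y|^2\le M^2N$, the remaining sites contribute at most $\varepsilon N/2$ to $\sum|y_i|$. In particular, $P(A<cN)\le e^{-\psi_0N/2}$.

## 3. The score cannot be flat

The following lemma is deterministic.

**Lemma 5.** Consider a sequence of pairs $(K,\sigma)$ with $N\to\infty$ and $\|K\|\le M$. Suppose that, at $\sigma$,
$$S=o(N),\qquad\sum_i|D_iS|=o(N),\qquad\|D^kS\|_F^2=o(N)\ \text{ for each }k\ge2.$$
Then $\sigma\cdot y=o(N)$.

*Proof.* **Step 1: small couplings are negligible.** We claim that
$$\lim_{\theta\downarrow0}\limsup_N\frac1N\sum_{i,j}K_{ij}^2\,1\{|K_{ij}|\le\theta\}=0.\tag{7}$$
Let $K'$ be the matrix of entries of modulus at most $\theta$. The absolute row sums of $K-K'$ are at most $M^2/\theta$, so $\|K'\|\le M+M^2/\theta$.

If (7) fails, there are $\varepsilon>0$, a subsequence, and $\theta=\theta_N\to0$ slowly enough that
$$\|K'\|_F^2\ge\varepsilon N,\qquad\|K'\|^{2k}\|D^kS\|_F^2=o(N)\ \text{ for every }k\ge3.$$
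The last expression bounds $\sum_o|D^kS[K'_o,\dots,K'_o]|^2$, where $K'_o$ is row $o$ of $K'$. A positive fraction of the rows have $|K'_o|^2\ge\varepsilon/2$. We can therefore choose $o=o_N$ such that $u=K'_o$ satisfies
$$|u|^2\ge\varepsilon/2,\qquad y_o=O(1),\qquad D^kS[u,\dots,u]\to0\ \text{ for every }k\ge3.$$
Put $x=Ku$. Then $|x|\le M^2$ and $x_o=|u|^2\ge\varepsilon/2$. We next show that
$$D^kS[u,\dots,u]=-\sum_lx_l^k\chi^{(k)}(y_l)+O(\theta),\qquad k\ge3.\tag{8}$$

Let $s_l=\sum_iK_{li}^2u_i^2$, so that $s_l\le C\theta^2$ and $\sum_ls_l\le C$. The power sums $p_r=\sum_i(B_{li}u_i)^r$ satisfy $|p_1|\le C$, and $|p_r|\le C\theta^{r-2}s_l$ for $r\ge2$. By inclusion–exclusion, the sum of $\prod_{j\le k}B_{li_j}u_{i_j}$ over distinct indices equals
$$(Bu)_l^k+O\big(s_l(\theta+|(Bu)_l|)\big).$$
By Cauchy–Schwarz, these errors sum over $l$ to $O(\theta(1+|\xi|))$. Also $|Bu-x|\le C|\xi|$ and $\max_l|(Bu-x)_l|\le C|\xi|\theta$. As $k\ge3$, it follows that $\sum_l|(Bu)_l^k-x_l^k|\le C\theta(1+|\xi|)^k$. Substituting in (3) proves (8).

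Order the sites by decreasing $|x_l|$, so that $|x_l|\le M^2/\sqrt l$. Pass to a subsequence on which $(x_l,y_l)\to(\alpha_l,\eta_l)\in\mathbb R\times[-\infty,\infty]$ for each $l$. Discard the indices with $\alpha_l=0$ or $|\eta_l|=\infty$. At least one index remains, because of the site $o$. By (8) and dominated convergence,
$$\sum_l\alpha_l^k\chi^{(k)}(\eta_l)=0\qquad\text{for all }k\ge3.$$

The function $\chi'''$ is bounded on the strip $|\operatorname{Im}z|\le1$, and $\sum|\alpha_l|^3<\infty$. Hence
$$g(z)=\sum_l\alpha_l^3\chi'''(\eta_l+\alpha_lz)$$
is meromorphic on $\mathbb C$, and only finitely many terms have poles in any compact set. All its derivatives vanish at $0$, so $g\equiv0$.

On the other hand, every pole $z_0$ of $\chi(\eta_l+\alpha_lz)$ is simple, with residue $\mathrm i\operatorname{Im}z_0\neq0$. This residue does not depend on $l$, so the poles in $g$ cannot cancel. This contradiction proves (7).

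**Step 2: $\|K\|_F^2=o(N)$.** Suppose not. By (7), along a subsequence at least $\varepsilon N$ rows contain an entry of modulus at least $\varepsilon$, for some $\varepsilon>0$. We take a local limit around one of these rows.

Join $i$ and $j$ if $|K_{ij}|>1/r$, and let $\mathcal B_r(o)$ be the ball of radius $r$ about $o$ in this graph. The degrees are at most $M^2r^2$. So the size of each ball, and the number of balls containing a given site, are bounded in terms of $r$.

By Markov's inequality there are $L_r,\theta_r>0$ such that, for large $N$, all but a fraction $\varepsilon2^{-r-1}$ of the sites $o$ have the following properties:

- $|y_j|\le L_r$ and $\sum_lK_{jl}^21\{|K_{jl}|\le\theta_r\}\le1/r$ for all $j\in\mathcal B_r(o)$;
- every derivative of $S$ at $\sigma$ of order at least two, with indices in $\mathcal B_r(o)$, has modulus at most $1/r$.

Among the $\varepsilon N$ rows above, choose $o_N$ so that, for each $r$, these properties hold for all large $N$. Label the sites of $\mathcal B_1\subset\mathcal B_2\subset\cdots$ consecutively. Pass to a subsequence on which the sizes of the balls, the couplings, the spins and the fields all converge.

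We obtain an at most countable set $\mathcal V$, spins $\sigma_l$, finite fields $y_l$, and a nonzero symmetric matrix $K$ on $\mathcal V$ whose rows have Euclidean norm at most $M$. For finite $F\subset\mathcal V$, let $\sigma^F$ be $\sigma$ flipped on $F$, and put
$$y_l(\sigma^F)=y_l-2\sum_{i\in F}K_{li}\sigma_i.$$

Before the limit, $D_jD_kS(\sigma^F)$ is a bounded linear combination of derivatives at $\sigma$ of order at least two, so it tends to zero. We have $|D_jD_k\chi(y_l)|\le C|K_{lj}K_{lk}|$, and the first property controls the tails in $l$. Hence, in the limit,
$$2K_{jk}=\sum_{l\in\mathcal V}D_jD_k\chi(y_l)\quad\text{at every }\sigma^F,\qquad j\ne k.\tag{9}$$

Suppose first that $\ell=\sum_l|K_{jl}|$ is finite. By (9), the function $2y_j-\sum_lD_j\chi(y_l)$ takes the same value at all $\sigma^F$. The oscillation of $2y_j$ over these configurations is $4\ell$. Since $|\chi'|\le3/2$, the oscillation of the sum is at most $3\ell$. Thus $\ell=0$. In other words, no nonzero row is summable.

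Now let $\Lambda$ index finitely many nonzero rows. We claim that $F$ can be chosen to make $\min_{l\in\Lambda}|y_l(\sigma^F)|$ arbitrarily large. Consider the vectors
$$\Big(y_l-2\sum_ip_iK_{li}\sigma_i\Big)_{l\in\Lambda},$$
where $p\in[0,1]^{\mathcal V}$ has finite support. They form a convex set on which each coordinate is unbounded.

Such a set contains points with all coordinates arbitrarily large in modulus. This follows by induction on $|\Lambda|$: an affine function with modulus at least $L'>L$ at one end of a segment has modulus below $L$ on at most a fraction $2L/(L'-L)$ of the segment.

Given such a point, put each $i$ into $F$ independently with probability $p_i$. Each $y_l(\sigma^F)$ then has variance at most $M^2$, so some outcome lies within $M|\Lambda|^{1/2}$ of the point. This proves the claim.

Since $\chi''$ vanishes at infinity and $\sum_l|K_{lj}K_{lk}|<\infty$, the right side of (9) can now be made arbitrarily small. So $K=0$, a contradiction.

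**Step 3.** By Taylor's formula and Step 2,
$$\sum_i\sigma_iD_iS=2\sigma\cdot y-\sum_ly_l\chi'(y_l)+O(\|K\|_F^2)=2S+\sum_l(y_lt_l-y_l^2w_l)+o(N).$$
The last sum is therefore $o(N)$. The function $x\tanh x-x^2\operatorname{sech}^2x$ is positive for $x\ne0$, and $|y|^2\le M^2N$. Arguing as for (6), we get $\sum_l|y_l|=o(N)$. ∎

## 4. The variance does not degenerate

**Proposition 6.** There is $c_0=c_0(M,\psi_0)>0$ such that $P(T<c_0N)\le C/N$.

*Proof.* Otherwise there is a sequence of models with $N\to\infty$, $\eta_N\to0$ and $P(T\le\eta_NN)\ge1/N$. Let $P^*$ be proportional to $\exp(-N^{-3/4}T)P$. Then
$$P^*(T>\eta_NN+N^{7/8})\le Ne^{-N^{1/8}},$$
so $\limsup E^*T/N\le0$. Also $dP^*/dP\le e^{CN^{1/4}}$, so (5) gives $P^*(\sigma\cdot y>\psi_0N)\to1$.

The local fields of $P^*$ are $y-N^{-3/4}DT$. By (4), they are within Euclidean distance $CN^{-1/4}$ of $y$. The identity (1) for $P^*$ therefore gives
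$$\Big|E^*[\delta(u)f]-E^*\sum_iw_iu_iD_if\Big|\le CN^{-1/4}E^*\big[|u|(|f|+|Df|)\big].\tag{10}$$

We apply (10) three times.

1. Taking $(u,f)=(y,S)$ gives $E^*S^2=o(N)$.
2. Taking $u=DS$ and $f=\delta(DS)=(\sigma-t)\cdot DS$, and using (2), gives $E^*\delta(DS)^2\le CN$.
3. Taking $(u,f)=(DS,S)$ and using Cauchy–Schwarz gives $E^*\sum_iw_i(D_iS)^2=o(N)$.

At most $M^2N/L^2$ sites have $w_i<\operatorname{sech}^2L$. So the weights $w_i$ can be dropped from an $o(N)$ bound on a sum of bounded nonnegative terms. In particular, $G=(\tanh D_iS)_i$ satisfies $E^*|G|^2=o(N)$.

Next, let $H$ be any vector- or tensor-valued function with $\|H\|_F\le C\sqrt N$ and $\|\sum_jx_jD_jH\|_F\le C|x|$ for all $x$. We claim that
$$E^*\|H\|_F^2=o(N)\quad\Longrightarrow\quad E^*\sum_j\|D_jH\|_F^2=o(N).\tag{11}$$
Apply (10) to each entry $f$ of $H$, with $u=Df$, and sum. This gives
$$E^*\sum_jw_j\|D_jH\|_F^2=E^*\Big[H\cdot\sum_j(\sigma_j-t_j)D_jH\Big]+O(N^{3/4})=o(N).$$
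Dropping the weights proves (11).

Apply (11) to the regular function $G$. The rows of $D^2S$ have bounded norm. If $|D_iS|\le1$, then $|D_jD_iS|\le C|D_jG_i|$, and there are at most $C|G|^2$ other indices $i$. Hence $E^*\|D^2S\|_F^2=o(N)$. The same splitting gives $\sum_i|D_iS|\le C\sqrt N|G|$.

By Lemma 4, (11) and induction, $E^*\|D^kS\|_F^2=o(N)$ for every $k\ge2$. Markov's inequality and a diagonal argument now give configurations that satisfy the hypotheses of Lemma 5 and have $\sigma\cdot y>\psi_0N$. This contradicts that lemma. ∎

## 5. Normal approximation

Put $r=\max(T,c_0N)^{-1/2}$ and $W=rS$.

**Proposition 7.** Let $h=h_0(A/N,T/N)$, where $h_0:\mathbb R^2\to[0,1]$ is Lipschitz. Then
$$\sup_z\big|E[h\,(1\{W\le z\}-\Phi(z))]\big|\le CN^{-1/2},$$
where $C$ also depends on the Lipschitz constant.

*Proof.* By (4),
$$r\le CN^{-1/2},\qquad|Dr|\le C/N,\qquad\sum_i|D_i(hr)|\le CN^{-1/2}.$$
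Write $D_iW=rD_iS+e_i$, where $e_i=S(\sigma^i)D_ir$. Since $|S(\sigma^i)|\le|S|+C\sqrt N$, we have $E\sum_i|e_i|\le C$.

Let $f$ be the bounded solution of Stein's equation $f'(x)-xf(x)=1\{x\le z\}-\Phi(z)$. By [7, Lemma 2.3], the functions $f$, $f'$ and $xf(x)$ are bounded by $1$ in modulus, and $xf(x)$ is increasing. So $g(x)=xf(x)+1\{x>z\}$ is bounded and increasing, and $|f'(x)-f'(x')|\le|g(x)-g(x')|$. It follows that
$$|D_if(W)-f'(W)D_iW|\le2\,D_iW\,D_ig(W).$$
This use of monotonicity follows Shao and Zhang [16].

By (1),
$$E[hWf(W)]=E\Big[hr\sum_iv_iD_if(W)\Big]+O(N^{-1/2}).$$
By Proposition 6,
$$E\Big[hrf'(W)\sum_iv_iD_iW\Big]=E[hf'(W)r^2T]+O(N^{-1/2})=E[hf'(W)]+O(N^{-1/2}).$$
Let $d_i=(1+y_i^2)^{1/2}$, so that $|v_i|\le d_iw_i\le C$. It remains to show that
$$\mathcal R=E\sum_id_iw_i\,D_iW\,D_ig(W)\le C.$$
Put $u_i=d_iD_iS$. The bounds on $e_i$ and $Dr$, followed by (1), give
$$\mathcal R=E\sum_iw_iu_iD_i\big(rg(W)\big)+O(1)=E[rg(W)\delta(u)]+O(1).$$
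So it suffices to prove $E\delta(u)^2\le CN$.

Write $\delta(u)=G\cdot DS$ with $G_i=d_i(\sigma_i-t_i)$. The vectors $(d_i)$ and $(d_it_i)$ are regular. Hence $|G|\le C\sqrt N$ and $\|DG-\operatorname{diag}(d)\|\le C$. The product rule and $D_iD_iS=0$ then give $|D\delta(u)-u|\le C\sqrt N$. As $w_id_i^2$ is bounded, (1) yields
$$E\delta(u)^2=E\sum_iw_iu_iD_i\delta(u)\le CN.\qquad∎$$

**Proof of Theorem 1.** For $b\in[1/2,2]$, (2) gives $|DU(b)|,|DI(b)|\le C\sqrt N$. Differentiating in $b$, we get $|I'(b)|,|Q'(b)|\le CN$.

For a small constant $\varepsilon$, consider the event
$$\{A\ge cN,\ T\ge c_0N,\ |S|\le\varepsilon N\}.$$
It has probability at least $1-C/N$, by (4), (5), (6) and Proposition 6. On this event $U$ is strictly decreasing and has a root, and
$$\hat\beta-1=\frac SA\big(1+O(|S|/N)\big),\qquad\hat V=\frac{NT}{A^2}\big(1+O(|S|/N)\big).\tag{12}$$
This gives the bounds on $\hat V$. It also shows that $\hat W=\sqrt{N/\hat V}(\hat\beta-1)$ satisfies
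$$|\hat W-W|\le\min\big(CW^2/\sqrt N,\ |W|/3\big).$$
If $z$ lies between $W$ and $\hat W$, then $|W-z|\le\min(Cz^2/\sqrt N,|z|/2)$. This interval has Gaussian measure $O(N^{-1/2})$, uniformly in $z$. Proposition 7 with $h=1$ completes the proof. ∎

**Proof of Theorem 2.** Pass to a subsequence on which $(A/N,T/N)$ converges in law. By Proposition 7, it converges jointly with $W$, and the limit of $W$ is an independent standard normal. By (12), the first assertion holds with $V$ the limit of $NT/A^2$.

For the example, take $\beta=1$ and three blocks of $n$ spins, with average spins $s_1,s_2,s_3$. Up to an additive constant, let the Hamiltonian be
$$n\big[\tfrac L2(s_1^2+s_2^2)+\lambda s_1s_2+(s_1+s_2)s_3\big],\qquad|\lambda|\le10.$$
There are $8^n$ configurations. Comparing energies shows that, for large fixed $L$, we have $|s_1|,|s_2|\ge0.99$ with probability tending to one, uniformly in $\lambda$. It also shows that $P(s_1s_2>0)$ tends to $1$ at $\lambda=10$ and to $0$ at $\lambda=-10$. Choose $\lambda_n$ so that this probability equals $1/2$.

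For large $L$, the first two blocks contribute at most $0.01n$ to $A$. The field in the third block is $s_1+s_2$. So, with high probability, $A/n>0.2$ when $s_1s_2>0$, and $A/n<0.02$ otherwise. Along a subsequence, $(A/n,T/n)$ therefore converges to a law whose support contains points $(a_1,\tau_1)$ and $(a_2,\tau_2)$ with $a_1\ne a_2$.

Now add $kn$ isolated pairs of spins with unit coupling, where $k\ge1$ is fixed. The enlarged model satisfies (H). With $x=2k\operatorname{sech}^21$, the pairs add exactly $xn$ to $A$ and $2xn$ to $T$. So the support of $V$ contains
$$(3+2k)\,\frac{\tau_j+2x}{(a_j+x)^2},\qquad j=1,2.$$
The two fractions have different poles as functions of $x$, so they differ for some $k$. For that $k$, $V$ is not constant. Then $\sqrt VZ$ has kurtosis greater than $3$ and is not Gaussian. ∎

## 6. The Sherrington–Kirkpatrick model

Here $K=\beta J$, constants may depend on $\beta$, and $\mathbb E$ averages over the disorder. Condition (H) holds almost surely [5, §1.4]. By Theorem 1 and (12), it suffices to find the limits of $A/N$ and $T/N$.

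The law of the local fields has been described at high temperature [6] and for generic mixed $p$-spin models [3]. The SK model is not generic. We handle it by proving concentration at an exponential scale.

### 6.1. Standard inputs

We use the Parisi formula $\mathbb E\psi(\beta)\to\mathcal P(\mu)$ [11, 17]. We also use that $\Psi$ and $\Psi_x$ depend continuously on $\nu$ in the uniform norm, with $|\Psi_x|,|\Psi_{xx}|\le1$ [2].

Let $\nu$ have finite support, with atoms at $0$ and $1$. Let $(\pi_\alpha)$ be the associated Ruelle cascade, indexed by the leaves of a tree, with overlap $q(\alpha,\alpha')$ and $q(\alpha,\alpha)=1$. Let $z_1,\dots,z_N$ and $\zeta$ be independent centered Gaussian fields on the leaves. Each $z_i$ has covariance $\beta^2q$, and $\zeta$ has covariance $\beta^2q^2/2$. We use three standard facts [14, 15].

**(R1)** We have $\mathbb E\log\sum_\alpha\pi_\alpha\prod_i\cosh z_i(\alpha)=N\Psi(0,0)$ and $\mathbb E\log\sum_\alpha\pi_\alpha e^{\sqrt N\zeta(\alpha)}=\frac{N\beta^2}2\int_0^1q\,\nu[0,q]\,dq$.

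**(R2)** Multiply each $\pi_\alpha$ by a fixed positive integrable function of the fields at $\alpha$, and renormalize. The law of the overlap array of independently sampled leaves does not change.

**(R3)** Sample two leaves with weights proportional to $\pi_\alpha\cosh z_1(\alpha)\cosh z_2(\alpha)$. Their overlap $q$ has law $\nu$. Given $q$, and independently for $i=1,2$, the two values of $z_i$ are distributed as the endpoints of two copies of $X$ that agree until time $q$ and then evolve independently.

Fact (R3) is the change of density in [15, Lemma 3], written with Girsanov's theorem; see also [3].

### 6.2. Concentration of local-field observables

Given $Y$, let $\mathsf s\in\{\pm1\}$ have mean $\tanh Y$. Let $\phi(\pm1,\cdot)$ be bounded, with two bounded derivatives. Consider the two observables
$$G=\sum_i\phi(\sigma_i,y_i)\qquad\text{and}\qquad G=v\cdot K\chi'(y),$$
and associate with them, respectively, the constants
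$$\gamma=E\phi(\mathsf s,Y)\qquad\text{and}\qquad\gamma=a-\beta^2\kappa^2-\beta^2\!\int\rho^2d\mu+\beta^2E[\mathsf sv(Y)]\,E\chi''(Y).$$

**Proposition 8.** In both cases, for almost every realization of the disorder, $G/N\to\gamma$ in $P_\beta$-probability.

*Proof.* Write $\partial_{ij}=\partial/\partial K_{ij}$ for $i<j$. Direct differentiation gives
$$|G|\le CN(1+\|K\|),\qquad\sum_{i<j}(\partial_{ij}G)^2\le CN^2(1+\|K\|)^2.\tag{13}$$
Each moment of $\|K\|$ is bounded uniformly in $N$.

**Step 1: interpolation.** Choose measures $\nu_N\to\mu$ of the form in §6.1. We add $\lambda G$ to Guerra's interpolation [11]:
$$\varphi(s,\lambda)=\frac1N\mathbb E\log\sum_{\sigma,\alpha}2^{-N}\pi_\alpha\exp\Big(\tfrac{\sqrt s}2\sigma\cdot K\sigma+\sqrt{1-s}\,z(\alpha)\cdot\sigma+\sqrt{sN}\zeta(\alpha)+\lambda G\Big).$$
The observable $G$ does not depend on $s$. Let $\langle\cdot\rangle$ be the corresponding Gibbs average. For two replicas, put $R=\sigma\cdot\sigma'/N$ and $q=q(\alpha,\alpha')$.

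Gaussian integration by parts gives
$$\partial_s\varphi=-\frac{\beta^2}4\mathbb E\langle(R-q)^2\rangle+\frac{\beta^2\lambda}{2\sqrt sN^2}\sum_{i<j}\mathbb E\big\langle\sigma_i\sigma_j\big(\partial_{ij}G(\sigma)-\partial_{ij}G(\sigma')\big)\big\rangle.\tag{14}$$
By (13), the last term is $O(\lambda)$ for $s\ge1/2$, and $\varphi(s,\lambda)=\varphi(s,0)+O(\lambda)$. The function $\varphi(\cdot,0)$ is nonincreasing. By (R1), its total decrease is
$$\Delta=\mathcal P(\nu_N)-\mathbb E\psi(\beta)\to0.$$

Take $\lambda=\Delta^{1/2}+N^{-1/8}$ and integrate (14) over $[1-\sqrt\lambda,1]$. We find $s=s_N$ in this interval at which
$$\mathbb E\langle(R-q)^2\rangle\le C\sqrt\lambda\to0.\tag{15}$$
Fix these values of $s$ and $\lambda$. By (14) and convexity in $\lambda$,
$$\frac1N\mathbb E\log E_\beta e^{\lambda G}=\varphi(1,\lambda)-\varphi(1,0)\le\varphi(s,\lambda)-\varphi(s,0)+C\lambda^{3/2}+\Delta\le\frac\lambda N\mathbb E\langle G\rangle+o(\lambda).\tag{16}$$

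**Step 2: removing two spins.** We claim that, under $\mathbb E\langle\cdot\rangle$, the fields $y_1,y_2$ in two replicas converge to the law described in (R3) with $\nu=\mu$. We also claim that, in the limit, the four corresponding spins are conditionally independent, with means given by $\tanh$ of their fields.

Define a reduced system $\langle\cdot\rangle^-$ as follows. Delete the terms containing $\sigma_1$ or $\sigma_2$ from the interpolating Hamiltonian, and replace $G$ by the same observable $G^-$ for the submatrix $K^-$ on $\{3,\dots,N\}$. In this system $\sigma_1,\sigma_2$ are independent uniform signs. The system is independent of $z_1,z_2$ and of the first two rows of $K$.

Put $x_i=\sum_{j\ge3}K_{ij}\sigma_j$ for $i=1,2$. Then $y_i=x_i+O(|K_{12}|)$. The full system is the reduced one reweighted by $\exp(\sigma_1x_1+\sigma_2x_2+\mathcal E)$, where
$$\mathcal E=\sum_{i\le2}\sigma_i\big((\sqrt s-1)x_i+\sqrt{1-s}\,z_i\big)+\sqrt sK_{12}\sigma_1\sigma_2+\lambda(G-G^-).$$

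Let $\Omega$ be the event that $\|K\|\le3\beta$, $|K_{12}|\le N^{-1/3}$ and $\sum_j(K_{1j}^4+K_{2j}^4)\le C/N$. For large $C$, its probability tends to one. For $j\ge3$, the field $y_j$ differs from its reduced value by $e_j=K_{1j}\sigma_1+K_{2j}\sigma_2$. On $\Omega$ we have $\sum e_j^2\le C$ and $\sum e_j^4\le C/N$.

Expand $G$ to first order in $e$. On $\Omega$ the remainder is $O(\sum e_j^2+(N\sum e_j^4)^{1/2})=O(1)$, and we obtain
$$|G-G^-|\le C+C\sum_{i\le2}\sum_p\Big|\sum_{j\ge3}K_{ij}p_j\Big|.$$
For the first observable, $p=(\partial_y\phi(\sigma_j,y_j))_j$. For the second, $p$ ranges over $v$, $\chi'(y)$ and $\big(v'(y_j)(K^-\chi'(y))_j+\chi''(y_j)(K^-v)_j\big)_j$. All these vectors are evaluated in the reduced system, and have norm $O(\sqrt N)$ when $\|K^-\|\le3\beta$.

Given the reduced system and $(\sigma,\alpha)$, the inner sums are thus centered Gaussians of bounded variance, as are $x_i$ and $z_i$. Since $s\to1$ and $\lambda\to0$,
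$$\mathbb E\,1_\Omega\big\langle e^{\sigma_1x_1+\sigma_2x_2}|e^{\mathcal E}-1|\big\rangle^-\to0.$$
The normalizer $\mathcal Z=\langle\cosh x_1\cosh x_2\rangle^-$ is at least $1$ and has bounded mean. So we may drop $\mathcal E$, at a cost of $o(1)$ in expected total variation.

After this, the marginal of $(\sigma_3,\dots,\sigma_N,\alpha)$ has density at least $1/\mathcal Z$ with respect to the reduced system. Hence (15) implies $\mathbb E\langle(R-q)^2\rangle^-\to0$.

Given the reduced system, $x_1$ and $x_2$ are independent Gaussian fields with covariance $\beta^2R+O(1/N)$. Consider the reweighted average of a bounded continuous function of $(\sigma_i,x_i)_{i\le2}$ in two replicas. Replace $\mathcal Z$ by an empirical average over $n$ further replicas from the reduced system. Both quantities are at least $1$, so the error is $O(n^{-1/2})$, uniformly in $N$.

After integrating out the Gaussian fields, what remains is the mean of a fixed continuous function of the covariance matrix of $n+2$ replicas. Letting $N\to\infty$ and then $n\to\infty$, we may therefore replace $x_i$ by $z_i$. By (R2), applied conditionally on $K^-$, we may then replace the reduced system's weights on the leaves by $(\pi_\alpha)$.

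Now (R3) identifies the law, with $\nu=\nu_N$. It converges to the law for $\mu$, by continuity of $\Psi_x$ and Gronwall's inequality. The factor $e^{\sigma_1x_1+\sigma_2x_2}$ gives the stated conditional law of the spins. This proves both claims.

**Step 3: $\mathbb E\langle G\rangle/N\to\gamma$.** For the first observable, this follows from Step 2 and symmetry among the sites.

For the second, integrate by parts in $K_{12}$. By (13) and symmetry, $\mathbb E\langle|\partial_{12}G|\rangle\le C$. For any $\phi$ as above, write $\phi_2=\phi(\sigma_2,y_2)$. Then
$$N\,\mathbb E\langle K_{12}v_1\phi_2\rangle=\beta^2\,\mathbb E\big\langle v'(y_1)\sigma_2\phi_2+\sigma_1v_1\partial_y\phi_2+\sqrt s\,v_1\phi_2(\sigma_1\sigma_2-\sigma_1'\sigma_2')\big\rangle+O(\lambda).$$
Note that $E[v'(Y)+\mathsf sv(Y)]=\kappa$. By Step 2, the right side converges to
$$\beta^2\Big(\kappa E[\mathsf s\phi]+E[\mathsf sv]\,E[\partial_y\phi]-\int\rho(q)E[m_q\phi]\,\mu(dq)\Big),\tag{17}$$
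where the functions are evaluated at $(\mathsf s,Y)$.

For $\phi(\mathsf s,y)=\mathsf s$, the left side equals $\frac N{N-1}\mathbb E\langle y_1v_1\rangle$, which tends to $a$. Thus
$$a=\beta^2\Big(\kappa-\int\rho(q)\,Em_q^2\,\mu(dq)\Big).\tag{18}$$
For $\phi=\chi'=\tanh+v$, we have $E[\mathsf s\phi]=1-\kappa$ and $E[m_q\phi]=Em_q^2+\rho(q)$. Substituting these in (17) and using (18) gives the stated $\gamma$.

**Step 4: conclusion.** By (16) and Step 3,
$$\mathbb E\log E_\beta e^{\lambda G}\le N\lambda(\gamma+o(1)).$$
By (13), the gradient of $\log E_\beta e^{\lambda G}$ in $(g_{ij})$ has squared norm at most $CN(1+\|K\|)^2$. The Gaussian Poincaré inequality, applied twice, bounds its fourth central moment by $CN^2$.

Since $\lambda\ge N^{-1/8}$, the Borel–Cantelli lemma shows that the last display also holds almost surely without $\mathbb E$. So for each $\varepsilon>0$ and all large $N$,
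$$P_\beta(G/N>\gamma+\varepsilon)\le e^{-N\lambda\varepsilon/2}.$$
The limits in Steps 2 and 3 do not depend on the sign of the tilt. The same argument for $-G$ gives the lower tail. ∎

### 6.3. Proof of Theorem 3

Taylor's formula gives
$$T=2A-v\cdot K\chi'(y)+\sum_{i,l}\sigma_iv_iK_{il}^2\chi''(y_l)+O\Big(\sum_{i,l}|K_{il}|^3\Big).$$
Almost surely the error term is $o(N)$. A Wigner matrix with centered entries of finite fourth moment has norm $O(\sqrt N)$ almost surely [4]. Applying this to $(g_{il}^2-1)$ shows that $\|(K_{il}^2-\beta^2/N)_{i,l}\|\to0$.

By Proposition 8, for almost every realization of the disorder,
$$\frac AN\to a,\qquad\frac TN\to a+\beta^2\kappa^2+\beta^2\int\rho^2\,d\mu$$
in $P_\beta$-probability. Undoing the scaling in (12), we get $\hat V=\beta^2NT/A^2+o_P(1)\to V(\beta)$. Theorem 1 now gives the Gaussian limit.

For $\beta\le1$, the limiting free energy is $\beta^2/4=\mathcal P(\delta_0)$, by [1] and continuity at $\beta=1$. Hence $\mu=\delta_0$. Then $Y$ has density $e^{-\beta^2/2}\cosh y$ with respect to $\mathcal N(0,\beta^2)$, and $m_0=0$. By (18), $a=\beta^2\kappa$. Therefore
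$$V(\beta)=1+\frac{\beta^2}{a},\qquad a=\beta^2e^{-\beta^2/2}E[Z^2\operatorname{sech}(\beta Z)].\qquad∎$$
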